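\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\renewcommand{\SS}{\mathbb S}
\newcommand{\BB}{\mathscr B}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Integrable deformations of Liouville metrics]{A Liouville metric on the two-torus is not deformationally rigid among integrable metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

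\begin{abstract}
We prove that every Liouville metric on the two-torus can be deformed through integrable metrics that are not Liouville. When both of its profiles are nonconstant, this can be done without changing the foliation by invariant tori, up to diffeomorphism, and without destroying any rational invariant graph. Hence the counterpart of the local Birkhoff conjecture for geodesic flows on the torus is false, even for real-analytic metrics. We also show that every conformal class contains real-analytic metrics that have a Morse--Bott first integral but no first integral polynomial in the momenta. The metrics are built from finitely many interacting waves. Requiring their caustics to close up gives a Fredholm operator, and its kernel is eliminated by continuing the invariant densities of the Liouville tori to complex values of the first integral.
\end{abstract}

\maketitle

\section{Introduction}

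Every smooth Riemannian metric on the two-torus can be written as $g=e^{2L(x)}|dx|^2$ on $\TT^2=\RR^2/\Gamma$, for some lattice $\Gamma\subset\RR^2=\CC$. We describe a unit tangent vector by its base point $x$ and its Euclidean angle $\theta\in\SS^1=\RR/2\pi\ZZ$, and we set
\[
v(\theta)=(\cos\theta,\sin\theta),\qquad n(\theta)=(-\sin\theta,\cos\theta).
\]
Up to a change of time, the \emph{geodesic flow} is generated by the vector field
\begin{equation}\label{eq:X}
X=v(\theta)\cdot\nabla_x+\big(n(\theta)\cdot\nabla L\big)\,\partial_\theta
\qquad\text{on }\TT^2\times\SS^1.
\end{equation}

The metric is \emph{integrable} if there is a $\mathscr C^\infty$ function $F$ on $\TT^2\times\SS^1$ such that $XF=0$, with $dF\neq0$ on an open set of full measure. We call $F$ a \emph{Bott integral} if its critical set is a finite union of circles along which the Hessian is transversally nondegenerate. A \emph{polynomial integral of degree $d\geq1$} is a smooth real solution of $XQ=0$ which is a trigonometric polynomial of degree $d$ in $\theta$.

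\begin{remark}
Polynomial integrals are the nonconstant restrictions to the unit bundle of first integrals that are polynomial in the momenta. If there are none, then every real-analytic first integral on $T^*\TT^2$ is a function of the energy, as one sees by expanding it along the zero section.
\end{remark}

\subsection{Invariant Tori, Liouville Metrics, and Rigidity}

A \emph{Liouville metric} is a metric
\begin{equation}\label{eq:liouville}
g_0=\big(f_1(x_1/\ell_1)+f_2(x_2/\ell_2)\big)|dx|^2
\quad\text{on }\RR^2/(\ell_1\ZZ\times\ell_2\ZZ),
\end{equation}
whose \emph{profiles} $f_1,f_2$ are smooth and $1$-periodic, with $\min f_1+\min f_2>0$. It has the first integral
\[
F_0=f_2\cos^2\theta-f_1\sin^2\theta .
\]
For $-\min f_1<e<\min f_2$, the level $\{F_0=e\}$ consists of four invariant graphs over $\TT^2$. Such a graph is \emph{rational} if it is filled with closed geodesics. Rational graphs are destroyed by a typical perturbation.

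We say that a metric is \emph{non-Liouville} if it has no polynomial integral of degree $1$ or $2$, even on a finite cover. A folklore conjecture, discussed in \cite{CK,Hen,HKLV}, predicts a negative answer to the following question.

\medskip
\textbf{Question 1 (Global Problem).} \textit{Does a given conformal class on $\TT^2$ contain an integrable non-Liouville metric?}
\medskip

This is the analogue of the Birkhoff conjecture for convex billiards, with Liouville metrics in the place of ellipses. For billiards the local statement is a theorem: a table close to an ellipse which keeps its rational caustics is an ellipse \cite{ADK,KS}. The corresponding problem on the torus, studied in \cite{Hen}, is the following.

\medskip
\textbf{Question 2 (Deformational Problem).} \textit{Can a Liouville metric be deformed through integrable non-Liouville metrics? Can this be done while keeping all of its rational graphs?}

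\subsection{Main Result}

We answer both questions in the affirmative. For $\tau$ near $0$, let
\[
\Gamma_\tau=\ell_1\ZZ\oplus ie^{i\tau}\ell_2\ZZ\subset\CC .
\]

\begin{mainthm}
Let $g_0$ be a Liouville metric with nonconstant profiles. There are $\tau_0>0$ and a smooth family of metrics $g_\tau=e^{2L_\tau}|dx|^2$ on $\RR^2/\Gamma_\tau$, $|\tau|<\tau_0$, passing through $g_0$, with the following properties.
\begin{enumerate}
\item[(i)] There is a smooth family of fiber-preserving diffeomorphisms $\Phi_\tau$ from the unit bundle of $g_\tau$ to that of $g_0$, with $\Phi_0=\mathrm{id}$, such that $F_0\circ\Phi_\tau$ is a first integral of $g_\tau$.
\item[(ii)] For every primitive $k\in\Gamma_\tau$ other than $\pm\ell_1$ and $\pm ie^{i\tau}\ell_2$, there is an invariant graph filled with closed geodesics of $g_\tau$ of class $k$.
\item[(iii)] If $g_\tau$ has a polynomial integral of degree $d$ on a finite cover, then $d(\frac\pi2+\tau)\in\pi\ZZ$. In particular, $g_\tau$ is non-Liouville for $\tau\neq0$, and it has no polynomial integral for $\tau\notin\pi\QQ$.
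\end{enumerate}
If $g_0$ is real-analytic, then $L_\tau(x)$ is real-analytic in $(\tau,x)$.
\end{mainthm}

This deformation moves the conformal class. If we allow finitely many rational graphs to open into resonance zones, the conformal class can be kept fixed.

\begin{theorem}\label{thm:conformal}
Every Liouville metric $g_0$ belongs to a smooth family $(g_\varepsilon)$ of integrable metrics conformal to $g_0$ which are non-Liouville for $\varepsilon\neq0$. The family is real-analytic if $g_0$ is. If the profiles are Morse functions, each $g_\varepsilon$ has a Bott integral.
\end{theorem}

At a flat metric there is much more freedom. Let $\Gamma^*$ be the set of $\xi\in\RR^2$ with $\xi\cdot\Gamma\subset\ZZ$.

\begin{theorem}\label{thm:flat}
Let $\Gamma$ be any lattice, let $\xi_1,\dots,\xi_N\in\Gamma^*$, $N\geq2$, be pairwise linearly independent, and let $f_1,\dots,f_N$ be nonconstant smooth $1$-periodic functions. For small $\varepsilon$ there is a smooth family of integrable metrics
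\[
g_\varepsilon=\Big(1+\varepsilon\sum_{j=1}^Nf_j(\xi_j\cdot x)+\mathcal O(\varepsilon^2)\Big)|dx|^2
\quad\text{on }\RR^2/\Gamma,
\]
which is real-analytic if the $f_j$ are. Moreover, for $\varepsilon\neq0$:
\begin{enumerate}
\item[(a)] if the $f_j$ are Morse functions, then $g_\varepsilon$ has a Bott integral;
\item[(b)] $g_\varepsilon$ is non-Liouville unless $N=2$ and $\xi_1\perp\xi_2$;
\item[(c)] if $N=2$ and the angle between $\xi_1$ and $\xi_2$ is not in $\pi\QQ$, then $g_\varepsilon$ has no polynomial integral.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:classes}
Every conformal class on $\TT^2$ contains real-analytic metrics, arbitrarily close to a flat one, that have a Bott integral and no polynomial integral.
\end{corollary}

\begin{remark}
\textbf{(i)} In the Main Theorem and in Theorem \ref{thm:conformal}, the profiles are not assumed to be small or generic.\\
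\textbf{(ii)} Group the frequencies of a trigonometric polynomial by lines through the origin. Theorem \ref{thm:flat} then shows that \emph{every} trigonometric polynomial is tangent to an integrable conformal deformation of the flat torus. (The case of a single line is trivial.)
\end{remark}

\subsection{Comparison with Previous Literature}

Three works are closest to our results.
\begin{itemize}
\item[(i)] Henheik \cite{Hen} considered conformal deformations of Liouville metrics that are linear in the parameter and preserve sufficiently many rational graphs. He proved that they remain Liouville. For non-flat metrics this requires the perturbation to be a trigonometric polynomial in one or both variables, together with a smallness or genericity condition on the profiles. Our results show that this rigidity does not extend to general integrable deformations.
\item[(ii)] Corsi and Kaloshin \cite{CK} constructed an analytic non-Liouville metric that is integrable in a cone of the cotangent bundle. Our metrics are integrable on the whole unit bundle, separatrices included.
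\item[(iii)] Agapov, Bialy and Mironov \cite{ABM} deformed Liouville metrics into systems that are integrable on one energy level, by adding a small magnetic field. No magnetic field is present here.
\end{itemize}

Our use of the analyticity of invariant densities follows the work of Fierobe, Kaloshin and Sorrentino \cite{FKS} on the spectral rigidity of nearly elliptic billiards. There, periodic orbits give an operator with finite-dimensional kernel. The kernel is removed with the densities of the invariant curves of the ellipse, which form a total family because they depend analytically on the caustic. Invertibility then passes to nearby tables. We treat the kernel of a different operator in a similar way. While \cite{FKS} uses injectivity to exclude deformations, we use surjectivity to construct them.

Our local tools are also known. Bialy and Mironov \cite{BM1,BM2} found that polynomial integrals are governed by a semi-Hamiltonian system whose Riemann invariants are the critical values of the integral on the fibers. They suggested applying Tsarev's generalized hodograph method \cite{Ts} to it. Pavlov and Tsarev \cite{PT} did so locally, using L\"owner equations and the system of Gibbons and Tsarev \cite{GT}, of which \eqref{eq:GT} below is a trigonometric form. Local non-polynomial examples appear in \cite{AS}. What we add is global: we treat the free functions of the Gibbons--Tsarev system as unknowns, and choose them so that the hodograph solution is doubly periodic.

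\subsubsection{Other related works}
Which degrees of polynomial integrals can occur on the torus is a separate problem, which we do not address; see \cite{BKF,KD,BM2}. Isospectral deformations of Liouville metrics are studied in \cite{HKLV}. Recent rigidity theorems for other integrable systems include \cite{Koval,OAI} for billiards and \cite{KKT} for the Toda lattice.

\subsection{Organization of the Article}
\begin{itemize}
\item Section \ref{sec:outline} explains the strategy.
\item Section \ref{sec:waves} introduces wave metrics, proves that they are integrable, and restricts their polynomial integrals.
\item Section \ref{sec:closing} defines the closing operator and inverts its differential.
\item Section \ref{sec:proof} proves the results stated above.
\item Appendix \ref{app:goursat} solves the Goursat problems that we use.
\item Appendix \ref{app:total} proves the totality statement that removes the kernel.
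\end{itemize}

\section{Outline of the proof of the Main Theorem}\label{sec:outline}

The conformal factor of a Liouville metric is a function of two waves, $r_1=f_1$ and $r_2=f_2$. Their level curves are caustics of the geodesic flow, and they are straight and mutually orthogonal. We keep the two waves, but let the direction $\theta_j$ of the level curves of $r_j$ depend on $r=(r_1,r_2)$. Two families of objects then play a role:
\begin{enumerate}
\item[(D1)] the caustics, which have to be closed curves on the torus;
\item[(D2)] the invariant graphs $\{F_0=e\}$ of $g_0$, with the densities $(f_1+e)^{-1/2}$ and $(f_2-e)^{-1/2}$.
\end{enumerate}

\medskip
\noindent\textbf{Step 1 (local integrability).}
If the $\theta_j$ and the conformal factor solve the Gibbons--Tsarev system, the geodesic flow has a first integral. A solution of this system contains a free function of one variable for each $\theta_j$.

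\medskip
\noindent\textbf{Step 2 (using caustics).}
The caustics (D1) form one-parameter families, so their closing imposes one function's worth of conditions for each $j$. The linearization of these conditions at $g_0$ is a Fredholm operator of index zero.

\medskip
\noindent\textbf{Step 3 (using invariant graphs).}
We integrate an element of the kernel against the densities (D2). The result continues to an entire function of $e$ that vanishes at infinity. Hence the kernel is trivial.

\medskip
\noindent\textbf{Conclusion.}
By the implicit function theorem, the caustics can still be closed after shearing the lattice. Their homology classes are then no longer orthogonal, and this excludes a quadratic integral.

\section{Wave metrics}\label{sec:waves}

Fix $N\geq2$ and smooth $1$-periodic functions $f_1,\dots,f_N$. Set
\[
I_j=f_j(\RR),\qquad I=\textstyle\prod_jI_j,\qquad b=(f_1(0),\dots,f_N(0)).
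\]
Let $D_j\subset\CC$ be the $\delta$-neighborhood of $I_j$, for a small $\delta>0$, and let $D=\prod_jD_j$. We denote by $\BB(D)$ the real Banach space of bounded holomorphic functions on $D$ that are real at real points. We write $\partial_j=\partial/\partial r_j$. The \emph{$j$-th axis} through $b$ is the set of $r\in D$ with $r_i=b_i$ for all $i\neq j$.

\subsection{The Gibbons--Tsarev system}

Consider the following system for functions $\theta_j(r)$ and $u_j(r)$:
\begin{equation}\label{eq:GT}
\partial_i\theta_j=u_i\cot(\theta_j-\theta_i),\qquad
\partial_iu_j=-\frac{2u_iu_j}{\sin^2(\theta_j-\theta_i)},\qquad i\neq j.
\end{equation}
A solution is \emph{regular} if $\theta_j,u_j\in\BB(D)$ and $\inf_D|\sin(\theta_j-\theta_i)|>0$ for $i\neq j$. Since $\partial_iu_j=\partial_ju_i$, there is then a function $L(r)$ with $\partial_jL=u_j$. On each slice $\{r_j=\mathrm{const}\}$, the function $u_j$ solves a homogeneous linear equation, so it vanishes either everywhere or nowhere on that slice.

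To a regular solution we attach the vectors $n_j=n(\theta_j)$, the vector fields
\[
Y_i=\partial_i+q_i\,\partial_\theta,\qquad q_i(r,\theta)=u_i\cot(\theta-\theta_i),
\]
and the linear system
\begin{equation}\label{eq:lin}
\partial_iW_j=A_{ij}W_j+B_{ij}W_i,\qquad i\neq j,
\end{equation}
where
\[
A_{ij}=u_i\cot^2(\theta_j-\theta_i),\qquad
B_{ij}=-u_i\frac{\cos(\theta_j-\theta_i)}{\sin^2(\theta_j-\theta_i)}.
\]

A system of this shape is \emph{compatible} if, for distinct $i,j,l$, the equations give the same expression for $\partial_l\partial_i$ and $\partial_i\partial_l$ of each unknown with index $j$.

\begin{lemma}\label{lem:compat}
System \eqref{eq:GT} is compatible. For a regular solution, the fields $Y_i$ commute, system \eqref{eq:lin} is compatible, and $W_j=n_j\cdot k$ solves \eqref{eq:lin} for every constant vector $k$.
\end{lemma}

\begin{proof}
Put $c_i=\cot(\theta-\theta_i)$. For $i\neq l$ we have
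\[
\cot(\theta_i-\theta_l)=\frac{1+c_ic_l}{c_i-c_l},\qquad
\frac1{\sin^2(\theta_i-\theta_l)}=\frac{(1+c_i^2)(1+c_l^2)}{(c_i-c_l)^2}.
\]
Replacing derivatives by the right-hand sides of \eqref{eq:GT}, we obtain
\begin{align*}
Y_lq_i&=-\frac{2u_iu_lc_i}{\sin^2(\theta_i-\theta_l)}
-u_iu_l(1+c_i^2)\big(c_l-\cot(\theta_i-\theta_l)\big)\\
&=-\frac{u_iu_l(c_i+c_l)}{\sin^2(\theta_i-\theta_l)}.
\end{align*}
Thus $Y_lq_i=Y_iq_l$. This says that $[Y_i,Y_l]=0$, and at $\theta=\theta_j$ it is the compatibility condition for $\theta_j$. Differentiating in $\theta$ gives $Y_lq_i'=Y_iq_l'$, where $q_i'=\partial_\theta q_i$. Since $\partial_iu_j=2u_jq_i'(\theta_j)$, this is the condition for $u_j$.

With $\Delta=\theta_j-\theta_i$, we have $n_i=\cos\Delta\,n_j+\sin\Delta\,v(\theta_j)$. Hence
\[
\partial_in_j=-u_i\cot\Delta\;v(\theta_j)=A_{ij}n_j+B_{ij}n_i .
\]
Finally, the compatibility defect of \eqref{eq:lin} is a linear form in $W_i,W_l,W_j$. The coefficient of $W_j$ is $\partial_lA_{ij}-\partial_iA_{lj}$, which is zero because $A_{ij}=-q_i'(\theta_j)-u_i$. What remains vanishes on $(n_i\cdot k,n_l\cdot k)$ for all $k$. It is therefore zero, since $n_i$ and $n_l$ are independent.
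\end{proof}

\begin{definition}\label{def:wave}
Let $\xi_1,\dots,\xi_N\in\Gamma^*$ be pairwise linearly independent. Take a regular solution of \eqref{eq:GT} whose $u_j$ vanish nowhere. Let $\varphi_j:\RR^2\to\RR$ be smooth functions, set $r_j(x)=f_j(\varphi_j(x))$, and assume that
\begin{enumerate}
\item $\varphi_j(x)-\xi_j\cdot x$ is $\Gamma$-periodic;
\item $\nabla\varphi_j(x)$ is a nonzero multiple of $n_j(r(x))$ at every point.
\end{enumerate}
Then $e^{2L(r(x))}|dx|^2$ is called a \emph{wave metric} on $\RR^2/\Gamma$.
\end{definition}

Changing the signs of $r_j$, $f_j$ and $u_j$ simultaneously preserves the equations. In the next two subsections we may therefore assume that $u_j>0$ at real points.

\subsection{The first integral}

On $(D\cap\RR^N)\times\SS^1$, consider the analytic one-form
\[
\omega=S\,\Big(d\theta-\sum_iq_i\,dr_i\Big),\qquad S=\prod_i\sin(\theta-\theta_i).
\]
We call the hypersurfaces $\theta=\theta_j(r)$ and $\theta=\theta_j(r)+\pi$ the \emph{folds of index $j$}. At their points, $\omega$ is a nonzero multiple of $dr_j$. Hence $\omega$ never vanishes. By Lemma \ref{lem:compat} it defines an analytic foliation of codimension one, which is transverse to the folds. We give the $2N$ folds signs $\sigma=\pm1$ that alternate around $\SS^1$.

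\begin{proposition}\label{prop:integral}
Let $M$ satisfy $\min f_j+\min f_l+2M>0$ for all $j\neq l$. There is a smooth function $\mathcal F(r,\theta)$ near $I\times\SS^1$, constant on the leaves of $\omega$, such that $\partial_\theta\mathcal F\neq0$ off the folds, and
\begin{equation}\label{eq:fold}
\mathcal F=\sigma\,(r_j+M-y^2)
\end{equation}
near each fold of index $j$ and sign $\sigma$. Here $y(r,\theta)$ is analytic, vanishes on the fold, and satisfies $\partial_\theta y>0$.

For a wave metric, $F(x,\theta)=\mathcal F(r(x),\theta)$ is a first integral, and the metric is integrable. If all the $f_j$ are Morse functions, then $F$ is a Bott integral.
\end{proposition}

\begin{proof}
Take an open real box $R\supset I$ with closure in $D$, and let $r^*$ be its corner with the largest coordinates. The folds cut $R\times\SS^1$ into $2N$ strips. Fix a strip $\Sigma$, bounded below by a fold of index $j$ and sign $\sigma$, and above by a fold of index $l$.

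Starting at $(r,\theta)\in\Sigma$, lift the segment from $r$ to $r^*$ to a leaf, by solving $\dot\theta=\sum_iq_i\dot r_i$. All $\dot r_i$ are positive. The right-hand side therefore tends to $+\infty$ at the lower fold and to $-\infty$ at the upper one, so the solution stays between them. Let $\Theta(r,\theta)$ be its final value. The function $\Theta$ is analytic and $\partial_\theta\Theta>0$. It is constant on leaves, because the $Y_i$ commute.

The field $\sin(\theta-\theta_j)Y_j$ is analytic near the lower fold, tangent to the leaves, and transverse to the fold. Compose $\Theta$ with its flow for a short time, directed into $\Sigma$. This extends $\Theta$ across the fold as an analytic submersion which is constant on leaves. The same applies to the upper fold. Since the foliation induces $dr_j=0$ on a fold of index $j$, we get
\[
\Theta=a_-(r_j)\ \text{ on the lower fold},\qquad
\Theta=a_+(r_l)\ \text{ on the upper fold},
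\]
with $a_\pm'\neq0$. The identities $\partial_i\Theta=-q_i\,\partial_\theta\Theta$ show that $a_-'<0<a_+'$. Also $a_-(\min f_j)<a_+(\min f_l)$, because $\partial_\theta\Theta>0$. Thus the interval $a_-(I_j)$ lies strictly to the left of $a_+(I_l)$.

By the choice of $M$, there is a smooth function $\chi$ with $\chi'\neq0$ such that
\begin{equation}\label{eq:chi}
\begin{aligned}
\chi&=\sigma(a_-^{-1}+M)&&\text{near }a_-(I_j),\\
\chi&=-\sigma(a_+^{-1}+M)&&\text{near }a_+(I_l).
\end{aligned}
\end{equation}
Set $\mathcal F=\chi\circ\Theta$ on $\Sigma$. The definitions on the two sides of a fold of index $j$ extend analytically across it, are constant on leaves, and both equal $\sigma(r_j+M)$ on the fold. By transversality they agree near the fold. On the fold we have $\partial_\theta\mathcal F=0$, and $Y_j\mathcal F=0$ gives $\sigma+u_j\partial_\theta^2\mathcal F=0$. This proves \eqref{eq:fold}.

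For a wave metric, write $\nabla r_i=\beta_in_i$. Then $Xr_i=\beta_i\sin(\theta-\theta_i)$, and by \eqref{eq:X},
\[
X\theta=\sum_iu_i\beta_i\cos(\theta-\theta_i)=\sum_iq_i\,Xr_i .
\]
Hence $XF=0$. Critical points of $F$ lie over the folds, which have measure zero. Near a fold, $F=\sigma(f_j(\varphi_j)+M-y^2)$, and $d\varphi_j,dy$ are independent. The last assertion follows.
\end{proof}

\begin{remark}\label{rem:graphs}
Each value of $\Theta$ between $a_-(I_j)$ and $a_+(I_l)$ defines an invariant graph $\theta=\theta(x)$ on which $dF\neq0$. These graphs are pairwise disjoint. By the Liouville--Arnold theorem, the orbits on each of them are all closed or all dense.

Only countably many of these graphs are rational. Indeed, $X$ lies in the kernel of the differential of the contact form
\[
\eta=e^Lv(\theta)\cdot dx,
\]
so $\eta$ is closed on every invariant surface. Two of our graphs thus give closed forms $\eta_1,\eta_2$ on $\TT^2$, of unit $g$-norm, which differ at every point. If the first graph carries a closed geodesic of class $k$, integrating along it gives $[\eta_1](k)>[\eta_2](k)$. By symmetry, the second graph cannot carry one of the same class.
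\end{remark}

\subsection{Polynomial integrals}

\begin{proposition}\label{prop:poly}
Suppose that a wave metric has a polynomial integral of degree $d$ on a finite cover.
\begin{enumerate}
\item If $d\leq2$, then at most two of the $f_j$ are nonconstant.
\item If $N=2$ and $f_1,f_2$ are nonconstant, then the angle between $\xi_1$ and $\xi_2$ belongs to $\frac\pi d\ZZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
A finite cover of a wave metric is a wave metric, so we may assume that the integral $Q$ is defined on $\TT^2$. With $z=x_1+ix_2$, we have
\[
X=e^{i\theta}(\partial_z+iL_z\partial_\theta)+e^{-i\theta}(\partial_{\bar z}-iL_{\bar z}\partial_\theta).
\]
The coefficient $Q_d$ of $e^{id\theta}$ in $Q$ therefore satisfies $\partial_z(e^{-dL}Q_d)=0$. Hence $Q_d=Ce^{dL}$ for a constant $C\neq0$. This observation is classical; see \cite{Kol}.

The function $Q$ is constant on each graph of Remark \ref{rem:graphs} with dense orbits. For fixed $x$, the identity
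\begin{equation}\label{eq:dQ}
S\,dQ=(\partial_\theta Q)\,\omega,
\end{equation}
with $\omega$ pulled back to $\TT^2\times\SS^1$, thus holds for infinitely many $\theta$. Both sides are trigonometric polynomials in $\theta$, so it holds everywhere.

Let $f_j$ be nonconstant, and choose $t$ with $f_j'(t)\neq0$. Let $\gamma$ be a component of the fiber over $t$ of the submersion $\varphi_j:\TT^2\to\RR/\ZZ$. It is a closed curve tangent to $v(\theta_j)$. Its class $k_j\in\Gamma$ is nonzero and orthogonal to $\xi_j$. Along $\gamma$ we have $dr_j\neq0$, so \eqref{eq:dQ} gives $\partial_\theta Q=0$ at $\theta=\theta_j$.

\smallskip
(1) The even and odd parts of $Q$ under $\theta\mapsto\theta+\pi$ are both integrals. We may thus assume that $Q-2e^{dL}\Re(Ce^{id\theta})$ does not depend on $\theta$. The critical points of $Q(x,\cdot)$ then lie in at most two directions modulo $\pi$, independent of $x$. Each $k_j$ points in one of these directions, which proves (1).

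\smallskip
(2) We show that $Ck_1^d\in\RR$. The same argument gives $Ck_2^d\in\RR$, and the claim follows.

Take $j=1$. Let $c$ be the value of $r_1$ on $\gamma$, and let $x_*\in\gamma$ maximize $r_2$ on $\gamma$. For complex $\theta$, solve
\[
\frac{d\psi}{dr_2}=u_2\cot(\psi-\theta_2)\quad(\text{with }r_1=c),\qquad \psi(r_2(x_*))=\theta,
\]
in the direction of decreasing $r_2$. If $\Im\theta<0$, then $\Im\psi$ decreases, so the solution exists on all of $r_2(\gamma)$. It also exists for $\theta$ near $\theta_*=\theta_1(r(x_*))$, since $\theta_1(c,\cdot)$ is a solution. On the union of these two sets, define the holomorphic function
\[
J(\theta)=\oint_\gamma e^{L}\,v\big(\psi(r_2(x))\big)\cdot dx .
\]
Put $\zeta=e^{i\theta}$ and $L_*=L(r(x_*))$. As $\Im\theta\to-\infty$, the cotangent tends to $i$, so $\psi=\theta+i(L-L_*)+o(1)$. Since $2v(\psi)\cdot dx=e^{i\psi}d\bar z+e^{-i\psi}dz$, we get
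\begin{equation}\label{eq:asym}
J\sim\tfrac12e^{L_*}\,\overline{k_1}\,\zeta,\qquad
Q(x_*,\cdot)\sim Ce^{dL_*}\zeta^d\qquad(\zeta\to\infty).
\end{equation}

Near $\theta_*$ we use the coordinate $y$ of \eqref{eq:fold}. For small $y_0>0$, the equations $r_1-y^2=c-y_0^2$, $|y|\leq y_0$, define an annulus in a leaf, lying over a neighborhood of $\gamma$. Its boundary consists of the two lifts of $\gamma$ with $y=\pm y_0$. On this annulus $Q$ is constant by \eqref{eq:dQ}, and $\eta$ is closed. Hence $Q(x_*,\cdot)$ and, by Stokes' theorem, $J$ are even functions of $y$. They are real for real $y$, so they are also real on the arc $y\in i\RR$.

View $Q(x_*,\cdot)$ as a Laurent polynomial in $\zeta$. The set where it is real is a finite union of analytic arcs crossing at critical points, and it contains the unit circle. Follow the arc $y\in i\RR$ into $|\zeta|>1$, continuing it analytically through each crossing. It can neither meet itself nor return to the unit circle. Otherwise the nonconstant harmonic function $\Im Q(x_*,\cdot)$ would vanish on the boundary of a bounded region in $|\zeta|>1$. So the arc goes to infinity. By analyticity, $J$ is real along all of it. Now \eqref{eq:asym} gives $Ck_1^d\in\RR$.
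\end{proof}

\subsection{The hodograph equations}\label{sub:hodo}

We now look for the phases $\varphi_j$. Fix a regular solution of \eqref{eq:GT}, whose $u_j$ are allowed to vanish, and functions $m_l\in\BB(D_l)$.

For $c\in D_l$, consider the axes through the point obtained from $b$ by replacing $b_l$ with $c$. The $l$-th of these axes does not depend on $c$. By Proposition \ref{prop:goursat}, there is a unique solution $G^l(r;c)=(G^l_j)_j$ of \eqref{eq:lin} such that
\[
G^l_l=m_l(r_l)\ \text{on the $l$-th axis},\qquad
G^l_j=0\ \text{on the $j$-th axis for }j\neq l.
\]
It is holomorphic in $(r,c)$. On the hyperplane $r_l=c$, the components with $j\neq l$ solve a closed subsystem with zero data. Therefore
\begin{equation}\label{eq:Gzero}
G^l_j(r;r_l)=0,\qquad j\neq l.
\end{equation}

For $\varphi\in\RR^N$, write $r=(f_1(\varphi_1),\dots,f_N(\varphi_N))$, and define
\begin{align*}
Z_j(\varphi,x)&=\sum_{l=1}^N\int_0^{\varphi_l}G^l_j\big(r;f_l(t)\big)\,dt-n_j(r)\cdot x,\\
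P^l_j(r)&=\int_0^1G^l_j\big(r;f_l(t)\big)\,dt .
\end{align*}
The second formula makes sense for all $r\in D$, and each $P^l$ solves \eqref{eq:lin}.

\begin{proposition}\label{prop:hodo}
\begin{enumerate}
\item If a smooth map $\varphi(x)$ satisfies $Z(\varphi(x),x)=0$, then each $\nabla\varphi_j$ is a nonzero multiple of $n_j$.
\item Let $\xi_1,\dots,\xi_N\in\Gamma^*$, and assume that for every $j$
\begin{equation}\label{eq:closing}
\sum_lP^l_j\,\xi_l-n_j=0\quad\text{on the $j$-th axis through }b.
\end{equation}
Then $Z$ is invariant under $(\varphi,x)\mapsto\big(\varphi+(\xi_l\cdot k)_l,\,x+k\big)$ for all $k\in\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $i\neq j$. In $\partial Z_j/\partial\varphi_i$, the term coming from the upper limit of integration vanishes by \eqref{eq:Gzero}. By Lemma \ref{lem:compat},
\[
\frac{\partial Z_j}{\partial\varphi_i}=f_i'(\varphi_i)\,(A_{ij}Z_j+B_{ij}Z_i),
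\]
which is zero where $Z=0$. Differentiating $Z_j(\varphi(x),x)=0$ thus gives $(\partial Z_j/\partial\varphi_j)\nabla\varphi_j=n_j$.

(2) The translation changes $Z_j$ by $\sum_l(\xi_l\cdot k)P^l_j-n_j\cdot k$. This is a solution of \eqref{eq:lin} with zero data on the axes, so it vanishes.
\end{proof}

\section{Closing operator}\label{sec:closing}

We solve \eqref{eq:closing} near two reference solutions of \eqref{eq:GT}. Write $\langle\cdot\rangle_j$ for the average obtained by setting $r_j=f_j(t)$ and integrating over $t\in[0,1]$.

\medskip
\noindent\textbf{The flat reference.} Let $\xi_1,\dots,\xi_N$ be pairwise independent. Take $u_j=0$, constant angles $\theta_j$ with $n_j=\xi_j/|\xi_j|$, and $m_j=1/|\xi_j|$. In this case all indices are called \emph{weak}.

\medskip
\noindent\textbf{The Liouville reference.} Let $f_1,f_2$ be as in \eqref{eq:liouville}, and put $\rho=r_1+r_2$. Take
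\[
\theta_1=-\frac\pi2,\qquad\theta_2=0,\qquad u_1=u_2=\frac1{2\rho},
\]
so that $n_1=(1,0)$, $n_2=(0,1)$ and $L=\frac12\log\rho$. For $j=1,2$, take $\xi_j=n_j/\ell_j$ and $m_j=\ell_j$.

The indices $j\geq3$, if there are any, are called \emph{weak}. For these we take pairwise independent vectors $\xi_j$ off the coordinate axes. For $e\in(-\min f_1,\min f_2)$, let
\[
p_1=\pm\sqrt{r_1+e},\qquad p_2=\sqrt{r_2-e},\qquad
T_i=\langle1/p_i\rangle_i,\qquad h=\frac{p_1p_2}{\sqrt\rho}.
\]
The ratio $|T_1/T_2|$ has negative derivative in $e$. It runs from $+\infty$ to $0$, because $f_i-\min f_i$ vanishes at least to second order at a minimum. So there are a value $e=e_j$ and a sign of $p_1$ for which $(T_1,-T_2)$ is parallel to $\xi_j$. With this choice, define $u_j$, $\theta_j$ and the nonzero constant $m_j$ by
\begin{equation}\label{eq:weak}
u_j=0,\qquad \sqrt\rho\;v(\theta_j)=(p_1,p_2),\qquad m_j\xi_j=-h(b)\,(T_1,-T_2).
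\end{equation}
Then $\partial_1\theta_j=-u_1\tan\theta_j$ and $\partial_2\theta_j=u_2\cot\theta_j$, so \eqref{eq:GT} holds. The angles $\theta_j$ are distinct modulo $\pi$ on $I$. We fix $\delta$ so small that the solution is regular, and that $\rho$, $r_1+e_j$ and $r_2-e_j$ have positive real part on $\overline D$.

\medskip
We now perturb either reference by changing its data on the axes. On the $j$-th axis we prescribe $\theta_j=\kappa_j(r_j)$, with $\kappa_j\in\BB(D_j)$ close to its reference value. For weak $j$ we prescribe $u_j=\varepsilon/2$ on that axis, and for the other indices we keep the reference data of $u_j$. Proposition \ref{prop:goursat} gives a regular solution.

\begin{definition}
The \emph{closing operator} is the map
\[
\mathcal C(\kappa,m;\xi,\varepsilon)=(\mathcal C_1,\dots,\mathcal C_N)\in\prod_j\BB(D_j)^2,
\]
where $\mathcal C_j$ is the left-hand side of \eqref{eq:closing}. Its unknowns are $(\kappa,m)\in\prod_j\BB(D_j)^2$, and $(\xi,\varepsilon)\in(\RR^2)^N\times\RR$ are parameters.
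\end{definition}

By Proposition \ref{prop:goursat}, $\mathcal C$ is analytic near each reference point. Note that $P^j_j=m_j$ on the $j$-th axis.

\begin{theorem}\label{thm:invert}
At both reference points, $\mathcal C=0$ and the differential of $\mathcal C$ with respect to $(\kappa,m)$ is invertible.
\end{theorem}

\begin{proof}
We keep $\varepsilon=0$ throughout. For a weak index $l$ we then have $u_l\equiv0$, and only the $l$-th component of $G^l$ is nonzero. In the flat case this gives $\mathcal C_j=m_j\xi_j-n(\kappa_j)$, and the claim is clear.

In the Liouville case, it shows that $(\mathcal C_1,\mathcal C_2)$ depends only on the unknowns with indices $1,2$. For $j\geq3$, $\mathcal C_j$ depends only on those with indices $1,2,j$. The differential is block triangular, so it suffices to treat the diagonal blocks.

At the reference solution, $A_{12}$, $A_{21}$, $B_{12}$ and $B_{21}$ vanish. Hence
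\begin{equation}\label{eq:Gref}
(G^1_1,G^1_2)=(\ell_1,0),\qquad(G^2_1,G^2_2)=(0,\ell_2),
\end{equation}
and $\mathcal C_1=\mathcal C_2=0$.

\smallskip
\emph{The block of a weak index $j$.} Here $r_j$ is only a parameter. Changing $\kappa_j$ amounts to changing $e$ in the formula \eqref{eq:weak} for $\theta_j$, and $e\mapsto\kappa_j$ is a local diffeomorphism. For $i=1,2$,
\[
A_{ij}=\frac1{2p_i^2}-\frac1{2\rho}=\partial_i\log h .
\]
By \eqref{eq:Gref}, the difference $G^1_j-n_j\cdot(\ell_1,0)$ solves $\partial_iW=A_{ij}W$, so it is a multiple of $h$. The multiple is fixed by \eqref{eq:Gzero}. The same applies to $G^2_j$, and we find
\[
G^1_j=\ell_1\Big(-\frac{p_2}{\sqrt\rho}+\frac{h}{p_1|_{r_1=c}}\Big),\qquad
G^2_j=\ell_2\Big(\frac{p_1}{\sqrt\rho}-\frac{h}{p_2|_{r_2=c}}\Big).
\]
Since $n_j=(-p_2,p_1)/\sqrt\rho$, it follows that
\[
\mathcal C_j=m_j\xi_j+h(b)\,(T_1,-T_2).
\]
This vanishes at the reference point by \eqref{eq:weak}. Its differential in $(e,m_j)$ is multiplication by a constant $2\times2$ matrix. The matrix is invertible, because $h(b)\neq0$ and $\partial_e(T_1/T_2)\neq0$.

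\smallskip
\emph{The block of the indices $1,2$.} Let $\dot\kappa_j,\dot m_j$ be variations of the unknowns, and let $\alpha_j$ be the resulting variations of $\theta_j$. Linearizing \eqref{eq:GT} gives
\begin{equation}\label{eq:alpha}
\partial_2\alpha_1=-\frac{\alpha_1-\alpha_2}{2\rho},\qquad
\partial_1\alpha_2=\frac{\alpha_1-\alpha_2}{2\rho},
\end{equation}
with $\alpha_j=\dot\kappa_j$ on the $j$-th axis. The coefficients of \eqref{eq:lin} vary by
\[
\dot A_{12}=\dot A_{21}=0,\qquad\dot B_{21}=\partial_2\alpha_1,\qquad\dot B_{12}=-\partial_1\alpha_2 .
\]
Integrating \eqref{eq:lin} with \eqref{eq:Gzero} and \eqref{eq:Gref}, we obtain
\[
\dot P^2_1=\ell_2\big(\alpha_1-\langle\alpha_1\rangle_2\big),\qquad
\dot P^1_2=-\ell_1\big(\alpha_2-\langle\alpha_2\rangle_1\big).
\]
Since $\dot n_1=\alpha_1n_2$ and $\dot n_2=-\alpha_2n_1$, this yields
\[
\dot{\mathcal C}_1=\dot m_1\xi_1-\langle\alpha_1\rangle_2\,n_2,\qquad
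\dot{\mathcal C}_2=\dot m_2\xi_2+\langle\alpha_2\rangle_1\,n_1 .
\]
It remains to invert the operator
\[
\mathcal T:(\dot\kappa_1,\dot\kappa_2)\longmapsto\big(\langle\alpha_1\rangle_2,\langle\alpha_2\rangle_1\big)
\qquad\text{on }\BB(D_1)\times\BB(D_2).
\]
Geometrically, $\mathcal T$ measures the mean drift of the two families of caustics.

By \eqref{eq:alpha}, $\partial_2(\sqrt\rho\,\alpha_1)=\alpha_2/(2\sqrt\rho)$. Hence
\[
\langle\alpha_1\rangle_2=\sqrt{r_1+b_2}\,\big\langle\rho^{-1/2}\big\rangle_2\,\dot\kappa_1
+\Big\langle\rho^{-1/2}\int_{b_2}^{r_2}\frac{\alpha_2(r_1,s)}{2\sqrt{r_1+s}}\,ds\Big\rangle_2 .
\]
The coefficient of $\dot\kappa_1$ is bounded away from zero, as $\Re\rho>0$ on $\overline D$. Proposition \ref{prop:goursat} bounds $\alpha$ in terms of $\|\dot\kappa\|$, and \eqref{eq:alpha} then bounds $\partial_1\alpha_2$. So the second term is bounded and uniformly Lipschitz on $D_1$ for $\|\dot\kappa\|\leq1$. By the Arzel\`a--Ascoli theorem, it is a compact operator. The same holds for $\langle\alpha_2\rangle_1$. Thus $\mathcal T$ is Fredholm of index zero.

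If $\mathcal T\dot\kappa=0$, then Proposition \ref{prop:total} shows that $\alpha$ vanishes on a real rectangle with nonempty interior. By analyticity $\alpha=0$, and so $\dot\kappa=0$. Hence $\mathcal T$ is invertible.
\end{proof}

\begin{corollary}\label{cor:exist}
Fix one of the two references, and a lattice $\Gamma$ with $\xi_j\in\Gamma^*$ for all $j$. For $\Lambda\in\mathrm{GL}_2(\RR)$ near the identity and for small $\varepsilon$, there are a regular solution of \eqref{eq:GT} and phases $\varphi_j$ satisfying conditions (1) and (2) of Definition \ref{def:wave}, for the lattice $\Lambda\Gamma$ and the vectors $\Lambda^{-T}\xi_j$.

They depend smoothly on $(x,\Lambda,\varepsilon)$, and analytically if the $f_j$ are analytic. At $(\Lambda,\varepsilon)=(\mathrm{id},0)$ they give the flat metric or $g_0$, respectively. They define a wave metric if $\varepsilon\neq0$, or if there are no weak indices.
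\end{corollary}

\begin{proof}
By Theorem \ref{thm:invert} and the implicit function theorem, the equation $\mathcal C(\kappa,m;\Lambda^{-T}\xi,\varepsilon)=0$ has a solution $(\kappa,m)$ depending analytically on $(\Lambda,\varepsilon)$. Substitute $x=\Lambda x'$ and $\varphi_j=\xi_j\cdot x'+\psi_j$ in $Z$. By Proposition \ref{prop:hodo}(2), the result is a function of $(\psi,x',\Lambda,\varepsilon)$ which is $\Gamma$-periodic in $x'$.

At the flat reference, $Z_j=m_j(\varphi_j-\xi_j\cdot x)$. At the Liouville reference, $Z_j=\ell_j\varphi_j-x_j$ for $j=1,2$. For $j\geq3$, the function $Z_j$ involves only $x,\varphi_1,\varphi_2,\varphi_j$, and it is affine in $\varphi_j$ with slope $m_jh(r)/h(b)\neq0$. In both cases, $Z=0$ has a unique solution $\psi(x')$, which is periodic, and $\partial Z/\partial\psi$ is invertible.

Since $\RR^2/\Gamma$ is compact, the implicit function theorem continues this solution to nearby parameters, with the stated regularity. Proposition \ref{prop:hodo}(1) gives condition (2) of Definition \ref{def:wave}. We normalize $L$ by keeping $L(b)$ at its reference value, which is $0$ in the flat case. Finally, $u_j$ vanishes nowhere if its data on the $j$-th axis vanish nowhere.
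\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Apply Corollary \ref{cor:exist} to the Liouville reference with $N=2$, taking for $\Lambda$ the linear map that sends the generators of $\Gamma_0$ to those of $\Gamma_\tau$. We obtain a family of wave metrics $g_\tau$ through $g_0$, with the required regularity.

\medskip
\noindent\emph{Proof of (i).} Apply Proposition \ref{prop:integral} with $M=0$, giving the sign $-1$ to the folds of index $1$. For $\tau=0$, the function $r_2\cos^2\theta-r_1\sin^2\theta$ is annihilated by $Y_1$ and $Y_2$. On each strip it therefore equals $\chi_0\circ\Theta$, for some $\chi_0$ satisfying \eqref{eq:chi}. For small $\tau$, define $\chi_\tau$ by patching $\chi_0$ with the two functions in \eqref{eq:chi}, using a fixed partition of unity. The three functions agree at $\tau=0$, so $\chi_\tau'\neq0$. This gives $\mathcal F_\tau$ depending smoothly on $\tau$.

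On each circle, $\mathcal F_\tau(r,\cdot)$ has exactly four critical points. They are nondegenerate, and their values are alternately $-r_1$ and $r_2$. So $\mathcal F_\tau+r_1$ and $r_2-\mathcal F_\tau$ have smooth square roots which change sign at their zeros. The formulas
\[
\cos^2\vartheta=\frac{\mathcal F_\tau+r_1}{r_1+r_2},\qquad
\sin^2\vartheta=\frac{r_2-\mathcal F_\tau}{r_1+r_2}
\]
therefore define a diffeomorphism $\theta\mapsto\vartheta_\tau(r,\theta)$ of $\SS^1$, smooth in $(\tau,r)$, with $\vartheta_0=\theta$. Put
\[
\Phi_\tau(x,\theta)=\big(\ell_1\varphi_1(x),\ \ell_2\varphi_2(x),\ \vartheta_\tau(r(x),\theta)\big).
\]
This is a diffeomorphism for small $\tau$, and $F_0\circ\Phi_\tau=\mathcal F_\tau(r(x),\theta)$ is a first integral.

\medskip
\noindent\emph{Proof of (ii).} For $e\in(-\min f_1,\min f_2)$, the level $\{F_0\circ\Phi_\tau=e\}$ is regular and consists of four graphs. On them, $X\varphi_j$ is a nonzero multiple of $\sin(\theta-\theta_j)$. The four graphs thus realize the four possible pairs of signs of $(X\varphi_1,X\varphi_2)$. Moreover,
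\[
|X\varphi_1|\asymp|\cos\vartheta|\asymp\sqrt{f_1(\varphi_1)+e},\qquad
|X\varphi_2|\asymp|\sin\vartheta|\asymp\sqrt{f_2(\varphi_2)-e},
\]
with constants independent of $e$. So $\varphi_j$ changes by one unit in a time comparable to $|T_j(e)|$. The absolute value of the rotation number $\lim\varphi_2/\varphi_1$ is then comparable to $|T_1/T_2|$. It is continuous in $e$, so it takes every positive value. When it is rational, all orbits on the graph are closed, by the Liouville--Arnold theorem.

\medskip
\noindent\emph{Proof of (iii).} The vectors $\xi_1,\xi_2$ form the basis dual to the generators of $\Gamma_\tau$. The angle between them is $\pm(\frac\pi2+\tau)$ modulo $\pi$. Apply Proposition \ref{prop:poly}(2). \qed

\begin{proof}[Proof of Theorem \ref{thm:conformal}]
Use the Liouville reference with $N=5$. Choose pairwise independent $\xi_3,\xi_4,\xi_5\in\Gamma_0^*$ off the coordinate axes, and let $f_j(t)=\cos2\pi t$ for $j\geq3$. Corollary \ref{cor:exist} with $\Lambda=\mathrm{id}$ gives a conformal family through $g_0$, made of wave metrics for $\varepsilon\neq0$. Propositions \ref{prop:integral} and \ref{prop:poly}(1) complete the proof.
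\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Apply Corollary \ref{cor:exist} to the flat reference with $\Lambda=\mathrm{id}$. By \eqref{eq:GT}, $u_j=\varepsilon/2+\mathcal O(\varepsilon^2)$. After adding a constant to $L$, we have $2L=\varepsilon\sum_jr_j+\mathcal O(\varepsilon^2)$. Since $\varphi_j=\xi_j\cdot x+\mathcal O(\varepsilon)$, the expansion of $g_\varepsilon$ follows. Proposition \ref{prop:integral} gives integrability and (a), and Proposition \ref{prop:poly} gives (b) and (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classes}]
By Theorem \ref{thm:flat} with $f_1=f_2=\cos2\pi t$, it suffices to find two vectors of $\Gamma^*$ whose angle is not in $\pi\QQ$. Let $\xi,\xi'$ be a basis. The cotangents of the angles between $\xi$ and $\xi'+m\xi$, $m\in\ZZ$, form a nonconstant arithmetic progression. If all these angles were in $\pi\QQ$, two consecutive terms would be algebraic, and the whole progression would lie in one number field $K$. Then $K(i)$ would contain infinitely many roots of unity, which is impossible.
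\end{proof}

\appendix

\section{The Goursat problem}\label{app:goursat}

The local form of the next result is due to Darboux \cite{Dar}. We need it on the fixed domain $D$. The \emph{data} of a solution at a base point $b\in D$ are the restrictions of the unknowns with index $j$ to the $j$-th axis through $b$, for all $j$.

\begin{proposition}\label{prop:goursat}
\begin{enumerate}
\item A regular solution of \eqref{eq:GT} is determined by its data. For a real base point, all data sufficiently close to those of a regular solution belong to a regular solution, which depends analytically on them.
\item Given a regular solution, system \eqref{eq:lin} has a unique holomorphic solution for any base point and any bounded holomorphic data. It is bounded and holomorphic jointly in $r$ and the base point. In the supremum norm, it depends analytically on the data and on the regular solution.
\end{enumerate}
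\end{proposition}

\begin{proof}
Write either system as $\partial_iw_j=H_{ij}$, where $H_{ij}$ depends on $w_i$, $w_j$ and, in the linear case, on $r$. Let $r^{j,s}$ be the point with $j$-th coordinate $r_j$ and other coordinates $b_i+s(r_i-b_i)$. For a family $a=(a_i)_{i\neq j}$, put
\[
K_ja(r)=\int_0^1\sum_{i\neq j}(r_i-b_i)\,a_i(r^{j,s})\,ds .
\]
A solution with data $w^0_j$ satisfies
\begin{equation}\label{eq:volterra}
w_j=w_j^0+K_j(H_{ij})_{i\neq j}.
\end{equation}
Use the supremum norm with the weight $\exp(-\mu\sum_i|r_i-b_i|)$. It is equivalent to the usual norm, uniformly in $b$, and in it $\|K_j\|\leq1/\mu$. Taking $\mu$ large gives uniqueness. It also shows that the linearization of \eqref{eq:volterra} in $w$ is inverted by a Neumann series.

In case (1), the implicit function theorem now solves \eqref{eq:volterra} for nearby data. In case (2), the Neumann series solves it, and converges uniformly in $b$. In both cases the solution has the stated dependence.

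It remains to show that the defects $E_{ij}=\partial_iw_j-H_{ij}$ vanish. Differentiating \eqref{eq:volterra} gives
\[
E_{ij}(r)=\int_0^1s\sum_{l\neq i,j}(r_l-b_l)\,(\partial_iH_{lj}-\partial_lH_{ij})(r^{j,s})\,ds .
\]
By the compatibility proved in Lemma \ref{lem:compat}, $\partial_iH_{lj}-\partial_lH_{ij}$ is a linear combination of defects with bounded coefficients. On any relatively compact product of convex sets containing $b$, we thus have $\|E\|\leq\mathrm{const}\cdot\|E\|/\mu$ for all $\mu$. Hence $E=0$.
\end{proof}

\section{Liouville tori are total}\label{app:total}

The next statement plays the role that the totality of the densities of an ellipse plays in \cite[Appendix C]{FKS}.

\begin{proposition}\label{prop:total}
Let $J_1\supset I_1$ and $J_2\supset I_2$ be nondegenerate compact intervals with $\min J_1+\min J_2>0$. Let $\alpha_1,\alpha_2\in\mathscr C^1(J_1\times J_2)$ solve \eqref{eq:alpha}. If
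\[
\langle\alpha_1\rangle_2=0\ \text{ on }J_1,\qquad\langle\alpha_2\rangle_1=0\ \text{ on }J_2,
\]
then $\alpha_1=\alpha_2=0$.
\end{proposition}

\begin{proof}
Take the principal branches
\begin{align*}
p_1&=\sqrt{r_1+e},& e&\in U_1=\CC\setminus(-\infty,-\min J_1],\\
p_2&=\sqrt{r_2-e},& e&\in U_2=\CC\setminus[\min J_2,+\infty).
\end{align*}
Note that $U_1\cup U_2=\CC$. On $U_j$ we have $\Re(1/p_j)>0$, so $T_j=\langle1/p_j\rangle_j\neq0$. Hence there is a unique function $R_j(r,e)$ such that
\[
\partial_jR_j=\frac{\alpha_j}{p_j},\qquad\Big\langle\frac{R_j}{p_j}\Big\rangle_j=0,
\]
and it is holomorphic in $e\in U_j$. As $e\to\infty$ in $U_j$, the ratio of the values of $p_j$ at any two points of $J_j$ tends to $1$ uniformly. So $|T_j|\asymp|e|^{-1/2}$, and
\begin{equation}\label{eq:decay}
R_j/p_j=\mathcal O(1/|e|).
\end{equation}

Let $e\in U_1\cap U_2$. Since $p_1^2+p_2^2=\rho$, equations \eqref{eq:alpha} give
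\[
p_2\,\partial_2(\alpha_1p_2)-p_1\,\partial_1(\alpha_2p_1)
=-\frac{(p_1^2+p_2^2)(\alpha_1-\alpha_2)}{2\rho}+\frac{\alpha_1-\alpha_2}2=0 .
\]
Thus there is a function $\Psi$ on $J_1\times J_2$ with
\[
d\Psi=\alpha_1\frac{p_2}{p_1}\,dr_1+\alpha_2\frac{p_1}{p_2}\,dr_2 .
\]
Since $T_1T_2\neq0$, we can fix the additive constant by requiring that $\langle\langle\Psi/(p_1p_2)\rangle_2\rangle_1=0$.

By hypothesis,
\[
\partial_1\langle\Psi/p_2\rangle_2=\langle\alpha_1\rangle_2/p_1=0 .
\]
So $\langle\Psi/p_2\rangle_2$ does not depend on $r_1$, and the normalization forces it to be zero. Together with $\partial_2\Psi=p_1\alpha_2/p_2$, this shows that $\Psi=p_1R_2$. In the same way, $\Psi=p_2R_1$.

Consequently $R_1/p_1=R_2/p_2$ on $U_1\cap U_2$. For fixed $r$, these two functions glue to an entire function of $e$. By \eqref{eq:decay} it tends to zero at infinity, so it vanishes identically. Hence $R_1=R_2=0$, and $\alpha_j=p_j\,\partial_jR_j=0$.
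\end{proof}

\end{document}
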